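\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\TT}{\mathbb T^3}
\newcommand{\pt}{\partial_\tau}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\grad}{\operatorname{grad}}
\allowdisplaybreaks

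\title[Big bang formation with a perfect fluid]{Stable big bang formation for the Einstein-Euler-scalar field system with any subluminal sound speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the big bang singularity of the FLRW solutions to the Einstein-Euler-scalar field system on $\TT$ is stable, without symmetry assumptions, for every equation of state $p=K\varrho$ with $0\le K<1$. Dust and radiation are included. The same holds for all Bianchi I solutions whose limiting Kasner exponents lie in $(0,\frac{1+K}{2})$. Stability was previously known for $K>\frac13$ and nearly isotropic data. In our solutions the fluid may approach the speed of light arbitrarily close to points where it is at rest. The proof rests on an energy estimate for the connection coefficients of the rest frame of the fluid, which is uniform in the Lorentz factor.
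\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

A central question of mathematical cosmology is whether the big bang of the homogeneous models survives when their symmetry is removed. Belinskii and Khalatnikov \cite{BK} predicted that, in the presence of a scalar field, the singularity is approached monotonically, with a Kasner-like geometry at each point of space. In this picture ordinary matter, such as radiation or dust, becomes negligible and does not affect the outcome.

When the scalar field is the only source, the prediction is now a theorem. Andersson and Rendall \cite{AR} constructed analytic solutions with the expected asymptotics. Rodnianski and Speck \cite{RS} proved stability of the FLRW singularity, also for stiff fluids, and Fournodavlos, Rodnianski and Speck \cite{FRS} covered the whole subcritical family of Kasner solutions. There are versions which need no background solution \cite{OPR}, and versions which are local in space \cite{BO1,BOZ,FG}. Collisionless matter has been added in \cite{FU,AHS}.

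Much less is known when one adds the most common matter model of cosmology, a perfect fluid with $p=K\varrho$. Beyer and Oliynyk \cite{BO2} proved stability of the FLRW singularity for $\frac13<K<1$, in which case the fluid comes to rest. Away from isotropy, the Euler equations have been studied on prescribed backgrounds, in \cite{BO3} for large sound speeds and by Beyer \cite{B} in the regime where the fluid tends to the speed of light. For $0\le K<\frac13$, the simulations of Beyer, Marshall and Oliynyk \cite{BMO} show small perturbations of FLRW developing sharp spikes in the density. To our knowledge, stability of the singularity has not been proven for any $K\le\frac13$. There are two obstacles.

(i) For $K<\frac13$ the state of rest is repelling. Near a zero of the velocity the fluid varies on a length scale that shrinks to zero, so each spatial derivative costs a fixed power of the time remaining to the singularity.

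(ii) Elsewhere the Lorentz factor is unbounded, and the usual energy of the Euler equations degenerates relative to that of the gravitational field. A degeneracy of this kind also occurs in expanding cosmologies, where it restricts the sound speeds treated in \cite{FMO1,FMO2}.

We are thus led to the following problem:

\emph{Show that the big bang of the Einstein-Euler-scalar field system is stable for every $0\le K<1$, with no symmetry and with no condition on the zeros of the fluid velocity.}

Theorem \ref{main} solves it, for FLRW and for an explicit open set of anisotropic backgrounds. Theorem \ref{spikes} shows that spikes do form.

Our starting point is the idea behind Disconzi's local existence theorem \cite{D}, which goes back to Friedrich \cite{F}. One takes an orthonormal frame whose time-like vector is the four-velocity, regards its connection coefficients as unknowns, and splits the equations into a symmetric hyperbolic part and transport equations along the flow lines. In \cite{D} the velocity is kept away from the light cone. We observe that the acoustic block of this system, rescaled by the Lorentz factor, remains uniformly hyperbolic up to the light cone. The block containing the Weyl tensor does not, so we discard it. The shear, which the Weyl tensor would have controlled, is recovered instead from the transport of vorticity and a degenerate div-curl estimate. This removes obstacle (ii). Obstacle (i) is handled by differentiating at a scale between the width of the spikes and the size of the particle horizon.

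Several other ingredients are borrowed. The scalar field is used as time, as in \cite{BO1,BO2,BOZ}. The equations for the geometry are a version with lapse of the system of Fournodavlos and Smulevici \cite{FS}. From \cite{FRS} we take the use of structure coefficients, and the scheme of interpolating between ODE estimates and a high-order energy whose growth rate does not depend on the order. Gaining regularity by combining wave, transport and div-curl equations is an idea found, for the relativistic Euler equations, in Disconzi and Speck \cite{DS}. The variable $y$ of lemma \ref{ode} appears, in one space dimension, in Oliynyk \cite{O}.

\subsection{Outline of the paper and notation.}
Section \ref{setting} contains the equations and the results, section \ref{frames} the two frames and the reduced equations, and section \ref{proofs} the proofs. In section \ref{further} we discuss the hypotheses. Calculus inequalities and the derivation of the gravitational equations are left to the appendices.

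\begin{notation}
We write $\TT=(\mathbb R/2\pi\mathbb Z)^3$. Greek indices run from $0$ to $3$ and Latin ones from $1$ to $3$, and repeated indices are summed. The letters $A,B$ refer to coordinates, $I$ is a multi-index, and all other indices refer to frames. $\partial$ denotes spatial coordinate derivatives, $\|\cdot\|$ is the norm of $L^2(\TT,dx)$, and $\langle y\rangle=(1+|y|^2)^{1/2}$.
\end{notation}

\section{The basic setting and the main result.}\label{setting}

Fix $0\le K<1$. The unknowns are a metric $g$ of signature $(-+++)$, a scalar field $\phi$, a unit time-like vector field $u$, and a density $\varrho=e^{(1+K)\psi}$. The \emph{Einstein-Euler-scalar field system} is
\begin{gather}
\Ric=d\phi\otimes d\phi+(1+K)\varrho\,u^\flat\otimes u^\flat+\tfrac12(1-K)\varrho\,g,\qquad \Box_g\phi=0,\label{einstein}\\
u(\psi)+\dive u=0,\qquad \nabla_uu+K\big(\grad\psi+u(\psi)u\big)=0.\label{euler}
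\end{gather}
The two-form $d(e^{K\psi}u^\flat)$ is the \emph{vorticity}. The second equation in (\ref{euler}) says that its contraction with $u$ vanishes. By Cartan's formula, the vorticity is therefore invariant under the flow of any multiple of $u$.

\begin{defi}
An \emph{initial data set} consists of a Riemannian metric on $\TT$, a second fundamental form, and values for $\phi$, its normal derivative, $\psi$, and the tangential part of $u$. All are smooth and satisfy the Hamiltonian and momentum constraints.
\end{defi}

We use the standard local theory in the following form. Every initial data set has a smooth maximal globally hyperbolic development, unique up to isometry. Moreover, \emph{Cauchy stability} holds: for each $j$ there is an $s$ such that, given a compact slab of a development, data close to its data in $H^s$ have developments containing a slab close to it in $C^j$. See \cite{CB1} and \cite[Chapter IX]{CB2} for fluids and dust, and \cite{R} for scalar fields and Cauchy stability. In wave coordinates $\phi$ only adds one wave equation, which is treated like those for the metric.

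\begin{convention}
Time will increase toward the singularity, and we call this direction the past. The equations are invariant under $u\mapsto-u$, so we take $u$ to point to the past.
\end{convention}

\subsection{The homogeneous solutions.}
Let $0<p_1\le p_2\le p_3$ with $\sum p_i=1$, and put $H_*=(1-\sum p_i^2)^{-1/2}$. Let $\mu>0$ solve
\[
\pt\mu=-(1-K)H\mu,\qquad H=(H_*^2+3\mu)^{1/2},
\]
and put $P_i=H_*p_i+\frac13(H-H_*)$. If $n,l_i>0$ solve $\pt\log n=-H$ and $\pt\log l_i=-P_i$, then
\begin{equation}\label{bianchi}
g=-n^2d\tau^2+\sum_il_i^2(dx^i)^2,\qquad\phi=\tau,\qquad u=n^{-1}\pt,\qquad\varrho=n^{-2}\mu
\end{equation}
solves (\ref{einstein})--(\ref{euler}). As $\tau\to\infty$, both $\mu$ and $P_i-H_*p_i$ are $O(e^{-(1-K)H_*\tau})$. These are the Bianchi I solutions with limiting Kasner exponents $p_i$. The FLRW solutions are those with $p_i=\frac13$.

\subsection{Statement of the results.}

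\begin{theorem}\label{main}
Let $0\le K<1$. Fix a solution (\ref{bianchi}) with
\begin{equation}\label{range}
0<p_i<\frac{1+K}{2},\qquad i=1,2,3,
\end{equation}
and the data it induces on one of its slices. There is an integer $s$ such that, for every $\epsilon>0$, the maximal development of any initial data set sufficiently close to these data in $H^s$ has the following properties.
\begin{enumerate}
\item[(a)] For some $\tau_0$, the set $\{\phi=\tau_0\}$ is a Cauchy surface. Its past is $[\tau_0,\infty)\times\TT$, with $\phi=\tau$ and $g=-n^2d\tau^2+g_\tau$.
\item[(b)] Let $H/n>0$ be the mean curvature of the slices. Then $H$, and the principal curvatures divided by $H/n$, converge to continuous functions $H_\infty$ and $p_i^\infty$. These are within $\epsilon$ of $H_*$ and $p_i$, and $\sum(p_i^\infty)^2=1-H_\infty^{-2}$. The function $\log n+H_\infty\tau$ is bounded.
\item[(c)] The scalar curvature of $g$ satisfies $n^2R\to-1$. Every past inextendible causal curve from $\{\phi=\tau_0\}$ has finite length, and $R\to-\infty$ along it. In particular, there is no $C^2$ extension to the past.
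\item[(d)] Write $u=\Gamma(n^{-1}\pt+v)$ with $v$ tangent to the slices, and let $\overline\nabla$ be the connection of $g_\tau$. Then
\[
n^2\Gamma^2\varrho\to0,\qquad n\big(|\overline\nabla v|_{g_\tau}+|\overline\nabla\log\Gamma|_{g_\tau}+|\overline\nabla\log\varrho|_{g_\tau}\big)\to0.
\]
\end{enumerate}
The finite limits are taken as $\tau\to\infty$, and are uniform on $\TT$ and exponentially fast.
\end{theorem}

Condition (\ref{range}) holds for FLRW whatever the value of $K$. Part (d) says that the fluid's energy and spatial gradients are negligible on the scale set by the mean curvature. It does not say that the fluid stays close to the homogeneous one, and in general it does not.

\begin{theorem}\label{spikes}
Assume in addition that $K<p_1$, and let $\epsilon$ be small. Suppose that the data in theorem \ref{main} are invariant under $x\mapsto-x$ and have non-zero vorticity at $x=0$. Keep $x$ constant along the gradient lines of $\phi$. Then $\Gamma(\tau,0)=1$ for all $\tau$, whereas for some $l>0$ and all large $\tau$,
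\[
\sup_{|x|\le e^{-l\tau}}\Gamma\ge e^{l\tau},\qquad\sup_{|x|\le e^{-l\tau}}|\partial\log\varrho|\ge e^{l\tau}.
\]
Such data exist arbitrarily close to the homogeneous ones.
\end{theorem}

\section{The Einstein-Euler-scalar field system in the frame formalism.}\label{frames}

Throughout this section we are given a smooth solution for which $d\phi$ is time-like.

\subsection{Gauge fixing.}
Put $\tau=\phi$ and keep $x$ constant along the gradient lines of $\phi$, so that $g=-n^2d\tau^2+g_\tau$. Let $e_0=n^{-1}\pt$. Complete it to an orthonormal frame on one slice, and Fermi propagate the frame, that is, impose $g(\nabla_{e_0}e_i,e_j)=0$. Set $E_\alpha=ne_\alpha$, so that $E_0=\pt$. The remaining connection coefficients $G=(P,\omega,a)$ are defined by
\begin{equation}\label{conn}
\nabla_{E_i}e_0=-P_{ij}e_j,\qquad g(\nabla_{E_i}e_j,e_k)=\ve_{jkl}\omega_{il},\qquad\nabla_{E_0}e_0=a_je_j.
\end{equation}
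The matrix $P$ is symmetric and $a_j=E_j\log n$. We put $H=\tr P$ and $Q=P-H$, identifying scalars with multiples of the identity. For the fluid we write
\[
u=\Gamma(e_0+v_ie_i),\quad r=\Gamma^{-1},\quad\xi=\log\Gamma,\quad U=(v,\xi,\psi),\quad\mu=n^2\Gamma^2\varrho.
\]
The pair $(v,r)$ lies in the compact hemisphere $\{|v|^2+r^2=1,\ r\ge0\}$. A \emph{regular coefficient} is a function of $(v,r)$ which is smooth near this hemisphere, including its boundary $r=0$. All our estimates are uniform in $\Gamma$ because only regular coefficients occur.

\subsection{The reduced system for the geometry.}
We write $\simeq$ for equality up to a polynomial in $(G,\mu,v)$. The symbol $\cG$ denotes any linear combination of the quantities $E_i\omega$ and $E_ia$, of quadratic monomials in $(\omega,a)$, and of $\mu$ times polynomials in $v$. The following lemma is proven in appendix \ref{derivation}.

\begin{lemma}\label{gravity}
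We have
\begin{equation}\label{frame}
\pt\log n=-H,\qquad[\pt,E_i]=Q_{ij}E_j,\qquad[E_i,E_j]=c_{ijk}E_k,
\end{equation}
where $(\omega,a)\mapsto(c,a)$ is a constant linear isomorphism. $G$ satisfies the symmetric hyperbolic system
\begin{equation}\label{sym}
\begin{split}
\pt P_{ij}+E_ia_j-\ve_{ikl}E_k\omega_{lj}&\simeq0,\\
\pt\omega_{ij}+\ve_{ikl}E_kP_{lj}&\simeq0,\\
\pt a_j+E_iP_{ij}&\simeq0,
\end{split}
\end{equation}
as well as
\begin{gather}
\pt c_{ijk}=Q_{il}c_{ljk}+Q_{jl}c_{ilk}-Q_{kl}c_{ijl}+E_iQ_{jk}-E_jQ_{ik},\label{eqc}\\
\pt a_i=Q_{ij}a_j-E_iH,\label{eqa}\\
\pt P=\cG,\qquad H^2-|P|^2=1+\cG.\label{eqP}
\end{gather}
\end{lemma}

\subsection{The rest frame of the fluid.}
Let
\[
S_{ij}=\delta_{ij}-\frac{v_iv_j}{1+r},\qquad\text{so that}\qquad Sv=rv,\quad S^2=1-v\otimes v.
\]
Then $m_0=u$, $m_i=S_{ij}e_j+v_iu$ is an orthonormal frame. We rescale it to $V_\alpha=nr\,m_\alpha$. Explicitly,
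\begin{equation}\label{V}
V_0=\pt+v_iE_i,\qquad V_i=rT_i+v_iV_0,\qquad\text{where } T_i=S_{ij}E_j.
\end{equation}
The fields $T_i$ are tangent to the slices, and span only the plane orthogonal to $v$ when $r=0$. We introduce the unknowns
\[
\chi_0=V_0\psi,\qquad\chi_i=\sqrt K\,V_i\psi,\qquad\Theta_{ij}=g(\nabla_{V_i}u,m_j).
\]
In these terms (\ref{euler}) reads
\begin{equation}\label{eulerframe}
\tr\Theta=-\chi_0,\qquad g(\nabla_{V_0}u,m_i)=-\sqrt K\,\chi_i.
\end{equation}

\begin{notation}
$\cA$ denotes any linear combination, with regular coefficients, of the components of $(G,\chi,\Theta)$. Similarly, $\cR$ denotes any such combination of the components of $(E_iU,\omega,a)$.
\end{notation}

\begin{lemma}\label{rest}
The quantities $g(\nabla_{V_\alpha}m_\beta,m_\gamma)$, $V_\alpha\xi$, $V_\alpha\log n$, $V_0v$ and $T_iv$ are of the form $\cA$. Furthermore,
\begin{equation}\label{comm}
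[V_\alpha,V_\beta]=\sum_\gamma\cA\,V_\gamma,\qquad[V_0,T_i]=\sum_j\cA\,T_j.
\end{equation}
\end{lemma}

\begin{proof}
For a vector $X$, put
\[
b_j=g(\nabla_Xe_0,e_j),\qquad\gamma_{jk}=g(\nabla_Xe_j,e_k),\qquad\kappa_j=g(\nabla_Xu,m_j).
\]
Let $s=v/(1+r)$ and $u_j=\Gamma v_j=(1+\Gamma)s_j$. Then
\[
m_i=e_i+s_i(e_0+u),\qquad g(e_0,m_j)=-u_j,\qquad g(e_k,m_j)=\delta_{kj}+u_ks_j.
\]
Differentiating $\Gamma=-g(u,e_0)$ and $u_j=g(u,e_j)$ gives
\[
X\Gamma=u_j(\kappa_j-b_j),\qquad Xu_j=\kappa_j+(s\cdot\kappa)u_j-\Gamma b_j+\gamma_{jk}u_k,
\]
and hence
\begin{equation}\label{Xv}
X\xi=v\cdot(\kappa-b),\qquad Xv=rS\kappa-S^2b+\gamma v.
\end{equation}
Differentiating $m_i$, we find
\[
g(\nabla_Xm_i,m_j)=-b_iu_j+\gamma_{ij}+\gamma_{ik}u_ks_j-(Xs_i)u_j+s_i(b_j+b_ku_ks_j+\kappa_j).
\]
Up to a multiple of $s_is_j$, the term $(Xs_i)u_j$ equals $(\kappa_i-\Gamma b_i+\gamma_{ik}u_k)s_j$. The left side is antisymmetric in $i,j$, so the multiples of $s_is_j$ cancel. What remains is
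\begin{equation}\label{rotation}
g(\nabla_Xm_i,m_j)=\gamma_{ij}+s_i(b_j+\kappa_j)-s_j(b_i+\kappa_i),
\end{equation}
in which no factor $\Gamma$ is left.

If $X$ is $V_\alpha$ or $T_i$, then $b$, $\gamma$ and $X\log n$ are linear in $G$ with regular coefficients. If $X=V_\alpha$, then $\kappa=\cA$ by (\ref{eulerframe}) and the definition of $\Theta$. If $X=T_i$, then $r\kappa=\cA$, because $rT_i=V_i-v_iV_0$. The first assertion now follows from (\ref{Xv}) and (\ref{rotation}).

The first identity in (\ref{comm}) follows since $\nabla$ is torsion free and $V_\alpha\log(nr)=\cA$. With (\ref{V}) it gives $[V_0,rT_i]=\sum_j\cA\,rT_j+\cA V_0$. Applying both sides to $\tau$ shows that the last coefficient vanishes. As $V_0r=-rV_0\xi$, division by $r$ gives the second identity.
\end{proof}

\begin{lemma}\label{acoustic}
The fluid variables satisfy
\begin{equation}\label{wave}
\begin{split}
V_0\chi_0-\sqrt K\,V_i\chi_i&=\textstyle\sum\cA\cA+1+\frac12(1+3K)r^4\mu,\\
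V_0\chi_i-\sqrt K\,V_i\chi_0&=\textstyle\sum\cA\cA,
\end{split}
\end{equation}
and
\begin{equation}\label{transport}
V_0U=\cA,\qquad V_0r=r\cA,\qquad V_0\mu=\mu\cA.
\end{equation}
Moreover, let $\zeta=K\psi+\xi$ and $B_{ij}=E_iv_j+v_jE_i\zeta$. Then
\begin{equation}\label{Theta}
\Theta-SBS\ \text{ is linear in $(G,\chi)$, with regular coefficients.}
\end{equation}
\end{lemma}

\begin{proof}
Multiply the Raychaudhuri identity
\[
u(\dive u)+\nabla_\alpha u^\beta\nabla_\beta u^\alpha+\Ric(u,u)=\dive(\nabla_uu)
\]
by $(nr)^2$. By (\ref{eulerframe}) we have $nr\dive u=-\chi_0$ and $nr\nabla_uu=-\sqrt K\chi_im_i$. The quadratic term becomes $\Theta_{ij}\Theta_{ji}$, and $(nr)^2\Ric(u,u)=1+\frac12(1+3K)r^4\mu$. Lemma \ref{rest} then yields the first equation of (\ref{wave}). The second is (\ref{comm}) applied to $\sqrt K\psi$, and (\ref{transport}) is immediate from lemma \ref{rest}.

Since $\nabla_Xu$ is orthogonal to $u$, (\ref{V}) and (\ref{eulerframe}) give
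\[
\Theta_{ij}=S_{ik}S_{jl}\,r\,g(\nabla_{E_k}u,e_l)-\sqrt Kv_i\chi_j.
\]
Here $r\,g(\nabla_{E_k}u,e_l)$ equals $E_kv_l+v_lE_k\xi$ plus terms linear in $G$. Finally,
\[
KS_{ik}S_{jl}v_lE_k\psi=Kv_j\,rT_i\psi=v_j(\sqrt K\chi_i-Kv_i\chi_0),
\]
which proves (\ref{Theta}).
\end{proof}

The system (\ref{wave}) is symmetric. By (\ref{V}), its matrix coefficient of $\pt$ is
\begin{equation}\label{positive}
\begin{pmatrix}1&-\sqrt K\,v^T\\-\sqrt K\,v&1\end{pmatrix}\ge1-\sqrt K,
\end{equation}
however large $\Gamma$ may be. For pointwise estimates we use another form of the equations.

\begin{lemma}\label{ode}
$\pt U$ is linear in $(G,E_iU)$, with regular coefficients. The quantities $\nu=\psi+\xi+\log n$ and $y=\Gamma^{1-K}v$ satisfy
\begin{equation}\label{eqy}
\pt(\psi+\xi)=H+\cR,\qquad\pt\nu=\cR,\qquad\pt y=(P-KH)y+\Gamma^{1-K}\cR.
\end{equation}
In addition, with $C$ depending only on $K$,
\begin{equation}\label{compare}
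\tfrac12\langle y\rangle\le\Gamma^{1-K}\le\langle y\rangle,\qquad|\partial v|+|\partial\xi|\le C\frac{|\partial y|}{\langle y\rangle},\qquad\mu=e^{(1+K)\nu}(n\Gamma)^{1-K}.
\end{equation}
\end{lemma}

\begin{proof}
The first equation in (\ref{eqy}) is the continuity equation multiplied by $nr$, and the second follows from it and (\ref{frame}). Take $X=V_0$ in (\ref{Xv}), so that $b=a-Pv$ and $\kappa=-Kv\,\pt\psi+\cR$. This gives
\begin{align*}
\pt\xi&=-K|v|^2\pt\psi+v\cdot Pv+\cR,\\
\pt v&=-Kr^2v\,\pt\psi+Pv-(v\cdot Pv)v+\cR.
\end{align*}
Together with the continuity equation, these can be solved for $\pt U$, because $1-K|v|^2\ge1-K$. They also give
\[
\Gamma^{K-1}\pt y=\pt v+(1-K)v\,\pt\xi=Pv-Kv\,\pt(\psi+\xi)+\cR,
\]
which is the equation for $y$.

The first part of (\ref{compare}) follows from $\Gamma^{2-2K}=|y|^2+\Gamma^{-2K}$ and $\Gamma\ge1$. For the second, note that $\Gamma^{K-1}\partial y=\partial v+(1-K)v\,\partial\xi$. Since $v\cdot\partial v=r^2\partial\xi$, its scalar product with $v$ is $(1-K|v|^2)\partial\xi$. The last part restates the definition of $\mu$.
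\end{proof}

\subsection{The vorticity.}
Let $w$ be the restriction of $e^{K\psi}u^\flat$ to the slices, and $\Omega=dw$. We regard both as $\tau$-dependent forms on $\TT$. Let $L=\pt+\cL_{v_iE_i}$, where $\cL$ is the Lie derivative. Then $L$ commutes with $d$. The flow of $V_0$ preserves the vorticity and maps slices to slices, so
\begin{equation}\label{kelvin}
L\Omega=0.
\end{equation}
Put $\ell=ne^\zeta$. For one-forms and two-forms we use the normalized components $\hat\eta_i=\ell^{-1}\eta(E_i)$ and $\hat\eta_{ij}=\ell^{-1}\eta(E_i,E_j)$. Thus $\hat w=v$, and $\varpi:=\hat\Omega$ is given by
\begin{equation}\label{varpi}
\varpi_{ij}=B_{ij}-B_{ji}+a_iv_j-a_jv_i-c_{ijk}v_k.
\end{equation}
By (\ref{frame}), $[V_0,E_i]=-J_{ik}E_k$ with $J_{ik}=E_iv_k+\cA$. Also $V_0\log\ell=\cA$. For a two-form,
\begin{equation}\label{Lhat}
\widehat{L\eta}_{ij}=V_0\hat\eta_{ij}+(V_0\log\ell)\hat\eta_{ij}+J_{ik}\hat\eta_{kj}+J_{jk}\hat\eta_{ik},
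\end{equation}
and the same formula, with a single term in $J$, holds for one-forms.

\section{Proof of theorems \ref{main} and \ref{spikes}.}\label{proofs}

\subsection{Initial data.}
Given $\theta>0$, we set
\[
D_A=e^{-\theta\tau}\partial_A,\qquad E_i=f_i^AD_A,\qquad|z|_k^2=\sum_{1\le|I|\le k}\|D^Iz\|^2.
\]
The seminorm $|z|_k$ does not involve $z$ undifferentiated. We have
\begin{equation}\label{eqf}
D^I\pt=(\pt+\theta|I|)D^I,\qquad\pt f=(P-H+\theta)f.
\end{equation}
For a symmetric matrix $P$ with eigenvalues $P_i$ and trace $H$, define
\[
\mathfrak m(P)=\min_i\min\big\{\theta,\ (1-K)H,\ 2P_i,\ \theta+KH-P_i,\ H-P_i-\theta\big\}.
\]
Theorem \ref{main} will be deduced from the following statement, which involves no background solution.

\begin{prop}\label{global}
Let $0\le K<1$ and $\theta,\si,\Lambda>0$. There is an integer $N$ such that for every $M$ there exist $\tau_*$ and $C$ with the following property. Consider initial data with $\phi=\tau_0\ge\tau_*$ and $e_0\phi>0$, together with an orthonormal frame, such that $\mathfrak m(P)\ge5\si$, $|P|\le\Lambda$, and
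\begin{equation}\label{data}
e^{4\si\tau_0}\|(f,\omega,a,\mu)\|_{C^{N+1}(\TT)}+\|(P,v,\xi,\partial\psi)\|_{C^{N+1}(\TT)}\le M.
\end{equation}
Then the solution exists in the gauge of section \ref{frames} on $[\tau_0,\infty)\times\TT$, and
\begin{equation}\label{decay}
|f|+|\omega|+|a|+\mu\le Ce^{-4\si\tau},\qquad|D(f,G,U)|\le Ce^{-3\si\tau}.
\end{equation}
\end{prop}

\subsection{Energy estimates for the reduced system.}
In this subsection we consider a smooth solution on $[\tau_0,\tau_1)\times\TT$, $\tau_0\ge0$, such that $|P|\le\Lambda+1$ and
\begin{equation}\label{boot}
|f|+|\omega|+|a|+\mu+\sum_{1\le|I|\le2}|D^I(f,G,\mu,U)|\le\delta:=e^{-\si\tau}.
\end{equation}
Constants $C_*$ depend only on $K$ and $\Lambda$, while $C_N$ may also depend on $N$. We collect the unknowns, except for $\Theta$, in
\[
Z=(f,G,\mu,r,U,\chi).
\]
By lemma \ref{ode} and (\ref{Theta}), $\chi$ and $\Theta$ are linear in $(G,E_iU)$ with regular coefficients. Hence (\ref{boot}) and (\ref{varpi}) imply
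\begin{equation}\label{pointwise}
|\chi|+|\Theta|+|J|\le C_*,\qquad|DZ|+|D\Theta|+|DJ|+|\varpi|+|D\varpi|+|E_i\log\ell|\le C_*\delta.
\end{equation}

We begin with the div-curl estimate. The planes orthogonal to $v$ need not be integrable, so $[T_i,T_j]$ is not controlled by the fields $T_k$. For this reason the full curl appears on the right.

\begin{lemma}\label{divcurl}
For smooth $Y:\TT\to\mathbb R^3$, let $\widetilde Y=SY$ and $(\curl Y)_{ij}=E_iY_j-E_jY_i$. Then
\[
\sum_{i,j}\|T_i\widetilde Y_j\|\le C_*\big(\|T_k\widetilde Y_k\|+\|\curl Y\|+\|Y\|\big).
\]
\end{lemma}

\begin{proof}
Let $W_{ij}=T_i\widetilde Y_j$. Then $W-W^T=S(\curl Y)S+O(|Y|)$, and
\[
|W|^2=W_{ij}W_{ji}+\tfrac12|W-W^T|^2.
\]
By (\ref{boot}), the divergence of $T_i$ with respect to $dx$ is bounded. Moreover, $[T_i,T_j]=q_{ijk}E_k$, where $q$ and $T_lq$ are bounded. Two integrations by parts give
\[
\int W_{ij}W_{ji}=\|\tr W\|^2-\int q_{ijk}\widetilde Y_j\,E_k\widetilde Y_i+O(\|Y\|\,\|W\|).
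\]
In the last integral we substitute
\[
E_k\widetilde Y_i=S_{il}E_kY_l+O(|Y|)=T_iY_k+O(|\curl Y|+|Y|),
\]
and integrate $T_i$ by parts. That integral is then at most $C_*\|Y\|(\|W\|+\|\curl Y\|+\|Y\|)$ in absolute value. Young's inequality finishes the proof.
\end{proof}

\begin{prop}\label{energy}
For each $N\ge3$ there is a function $\cE(\tau)\ge0$ such that $|Z|_N\le C_*\cE$, $\cE(\tau_0)\le C_N(|Z|_N+|\varpi|_N)(\tau_0)$, and
\[
\frac{d}{d\tau}\cE^2\le(C_*+C_N\delta)\,\cE^2.
\]
\end{prop}

\begin{proof}
\emph{Step 1: definition of $\cE$.} On families $(z_I)$ indexed by $|I|=N$, let $\cN$ act by
\[
(\cN z)_I=\theta Nz_I+\sum_{A,B}I_B\,D_B(v_if_i^A)\,z_{I-1_B+1_A},
\]
where $1_A$ is the $A$-th unit multi-index. This collects the terms of order $N$ in $[D^I,V_0]$. By (\ref{boot}), $|\cN-\theta N|+|D\cN|\le C_N\delta$. The divergence of $v_iE_i$ is $O(\delta)$ and $\theta N>0$, so
\begin{equation}\label{L2}
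\frac{d}{d\tau}\|z\|^2\le C_N\delta\|z\|^2+2\|z\|\,\|(V_0+\cN)z\|.
\end{equation}
For $|I|=N$, let $X_I=(D^Iv_k)E_k$, and let $\Omega_I$ be the two-form with $\hat\Omega_I=D^I\varpi$. Define one-forms $\eta_I$ by the linear transport system
\begin{equation}\label{eta}
L\eta_I+(\cN\eta)_I=-\iota_{X_I}\Omega,\qquad\eta_I(\tau_0)=0.
\end{equation}
These account for the part of $\Omega_I$ caused by displacing the flow lines, which is the part we cannot bound in $L^2$. Put $\Xi_I=\Omega_I-d\eta_I$ and $\widetilde\eta_I=S\hat\eta_I$.

Equations (\ref{eqf}), (\ref{sym}), (\ref{transport}) and (\ref{wave}) together have the form
\begin{equation}\label{system}
A^0(v)\pt Z+A^i(v,r)f_i^AD_AZ=F(Z,\Theta).
\end{equation}
The matrices are symmetric, and $A^0\ge1-\sqrt K$ by (\ref{positive}). The function $F$ is smooth and does not depend on $\xi$ or $\psi$, so its arguments stay in a compact set. We define
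\[
\cE^2=\sum_{1\le|I|\le N}\int A^0D^IZ\cdot D^IZ\,dx+\sum_{|I|=N}\Big(\|\hat\eta_I\|^2+\|\hat\Xi_I\|^2+\sum_i\|T_i\widetilde\eta_I\|^2\Big).
\]
The first two assertions are clear. Let $\cF=\cE+|\Theta|_N$. We write $O_2(h)$ for a term whose $L^2$ norm is at most $C_Nh$.

\emph{Step 2: the unknowns $Z$.} Multiply (\ref{system}) by $(A^0)^{-1}$, apply $D^I$, and multiply by $A^0$ again. By (\ref{eqf}), (\ref{pointwise}), (\ref{moser2}) and (\ref{moser3}),
\[
A^0(\pt+\theta|I|)D^IZ+A^if_i^AD_AD^IZ=F_I+O_2(\delta\cF),
\]
where $|F_I|\le C_*(|D^IZ|+|D^I\Theta|)$. We have $|\pt A^0|\le C_*$ by lemma \ref{ode}, and $|D(A^if_i)|\le C_*\delta$. Take the scalar product with $D^IZ$, integrate, and sum over $I$. The derivative of the first sum in $\cE^2$ is then at most $(C_*+C_N\delta)\cF^2$.

\emph{Step 3: the vorticity.} By (\ref{moser1}) and (\ref{moser3}),
\[
|\varpi|_{N-1}+|J|_{N-1}+|V_0\log\ell|_N\le C_N\cF.
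\]
Write (\ref{kelvin}) in components using (\ref{Lhat}), and apply $D^I$ with $|I|=N$. The resulting terms are of four kinds.

First, the terms with at least $N$ derivatives on $\varpi$ make up the components of $L\Omega_I+(\cN\Omega_\bullet)_I$.

Second, there are the terms of $[D^I,V_0]\varpi$ with at least two derivatives on $vf$. They are products of derivatives of $D^2(vf)$ and of $D\varpi$, of total order $N-2$. By (\ref{moser1}) they are $O_2(\delta\cF)$.

Third, there are products in which both $\varpi$ and one of $J$, $V_0\log\ell$ are differentiated. These are $O_2(\delta\cF)$ for the same reason.

Fourth, all derivatives may fall on $J$ or $V_0\log\ell$. Since $|\varpi|\le C_*\delta$, these terms equal
\[
(E_iD^Iv_k)\varpi_{kj}+(E_jD^Iv_k)\varpi_{ik}+O_2(\delta\cF).
\]
By (\ref{pointwise}), this agrees up to $O_2(\delta\cF)$ with the components of $\cL_{X_I}\Omega=d\,\iota_{X_I}\Omega$.

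It follows that $L\Omega_I+(\cN\Omega_\bullet)_I+d\,\iota_{X_I}\Omega$ has components $O_2(\delta\cF)$. We subtract the exterior derivative of (\ref{eta}). The term $d\,\iota_{X_I}\Omega$ cancels, and the only new term is $d\cN\wedge\eta$. Hence $(L+\cN)\Xi$ has components $O_2(\delta\cF)$. The same is true of $(L+\cN)\eta$, by (\ref{eta}). In view of (\ref{Lhat}) and (\ref{pointwise}),
\begin{equation}\label{aux1}
\|(V_0+\cN)\hat\eta\|+\|(V_0+\cN)\hat\Xi\|\le(C_*+C_N\delta)\cF.
\end{equation}
Here $C_*$ is independent of $N$ because the coefficients in (\ref{Lhat}) do not act on the index $I$.

Next, $\widetilde\eta_{I,j}=\ell^{-1}\eta_I(T_j)$. Evaluate (\ref{eta}) on $T_j$ and use the second identity in (\ref{comm}):
\[
V_0\widetilde\eta_{I,j}+(\cN\widetilde\eta_j)_I=\sum_k\cA\,\widetilde\eta_{I,k}-(D^Iv_k)\varpi_{kl}S_{jl}.
\]
We apply $T_i$ and use (\ref{comm}) once more. Derivatives of the coefficients are bounded by $C_N\delta$. By (\ref{moser2}) and lemma \ref{rest},
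\[
T_iD^Iv=D^I(T_iv)+O_2(\delta\cE)=O_2(\cF).
\]
Therefore
\begin{equation}\label{aux2}
\sum_i\|(V_0+\cN)T_i\widetilde\eta\|\le(C_*+C_N\delta)\cF.
\end{equation}
From (\ref{L2}), (\ref{aux1}), (\ref{aux2}) and step 2 we obtain
\begin{equation}\label{almost}
\frac{d}{d\tau}\cE^2\le(C_*+C_N\delta)\cF^2.
\end{equation}

\emph{Step 4: recovery of $\Theta$.} Recall that $\Theta$ is the sum of a smooth function of $(G,v,r)$ and of regular coefficients times $f\,DU$. Both $f$ and $DU$ are $O(\delta)$. Thus (\ref{moser1}) and (\ref{moser3}) give
\[
\|D^I\Theta\|\le C_*\|D^IZ\|+C_N\delta\cE,\qquad1\le|I|\le N-1.
\]
Now let $|I|=N$. Call a function \emph{controlled} if its $L^2$ norm is at most
\[
C_*\Big(\|D^IZ\|+\|\hat\eta_I\|+\|\hat\Xi_I\|+\sum_i\|T_i\widetilde\eta_I\|\Big)+C_N\delta\cE.
\]
Put $Y'=D^Iv+vD^I\zeta$ and $Y=Y'-\hat\eta_I$. Both are controlled. By (\ref{moser2}),
\[
D^IB_{ij}=E_iY'_j+O_2(\delta\cE),\qquad D^I(SBS)_{ij}=T_i(SY')_j+O_2(\delta\cE).
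\]
The first relation and (\ref{varpi}) show that $\curl Y'-D^I\varpi$ is controlled. Moreover, $\curl\hat\eta_I-\widehat{d\eta_I}=O_2(\delta\cE)$, since $c$ and $E_i\log\ell$ are $O(\delta)$. Hence $\curl Y-\hat\Xi_I$ is controlled, and so is $\curl Y$.

The second relation and (\ref{Theta}) show that $D^I\Theta_{ij}-T_i(SY)_j$ is controlled. We take the trace and use $\tr\Theta=-\chi_0$ to see that $T_k(SY)_k$ is controlled. By lemma \ref{divcurl}, all $T_i(SY)_j$ are controlled, and therefore so is $D^I\Theta$.

Summing squares over $I$ gives $\cF\le(C_*+C_N\delta)\cE$. We insert this in (\ref{almost}) and use $\delta\le1$.
\end{proof}

\subsection{Existence up to the singularity.}

\begin{proof}[Proof of proposition \ref{global}]
Here $C$ may depend on $K,\theta,\si,\Lambda,N,M$, but not on $\tau_0$ or $\tau_1$. Note that $\theta\ge5\si$. Consider the conditions
\begin{equation}\label{boot2}
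\mathfrak m(P)\ge4\si,\qquad|P|\le\Lambda+1,\qquad\text{and (\ref{boot})}.
\end{equation}
For large $\tau_*$ they hold strictly at $\tau_0$. Let $[\tau_0,\tau_1)$ be the maximal interval on which the solution exists in our gauge and satisfies (\ref{boot2}).

\emph{Choice of $N$.} We have $\cE(\tau_0)\le C$, and $\delta$ is integrable. Proposition \ref{energy} therefore gives $|Z|_N\le Ce^{\lambda\tau}$, where $\lambda$ depends only on $K$ and $\Lambda$. Fix
\[
N\ge5+2(4\si+\lambda+2\theta)/\si.
\]
Then (\ref{GN}) implies the following, for every component $z$ of $Z$ or $DZ$ and every $0\le k\le4$:
\begin{equation}\label{interp}
\|z\|_\infty\le Ce^{-k\si\tau}\quad\Longrightarrow\quad\|Dz\|_\infty+\|D^2z\|_\infty\le Ce^{-(k-1)\si\tau}.
\end{equation}

\emph{The frame and the spatial connection.} The symmetric matrix $P-H+\theta$ is at most $-4\si$. So (\ref{eqf}) gives $|f|\le Ce^{-4\si\tau}$, and hence $|E_iP|\le Ce^{-5\si\tau}$.

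The linear map acting on $c$ in (\ref{eqc}) is symmetric. On tensors antisymmetric in $i,j$ its eigenvalues are $P_i+P_j-P_k-H$ with $i\ne j$. Each of these equals $P_i-H$, $P_j-H$ or $-2P_k$, and so is at most $-4\si$. The same bound holds for $Q$ in (\ref{eqa}). Thus $|\omega|+|a|\le Ce^{-4\si\tau}$. With (\ref{interp}) and (\ref{boot}), we obtain
\[
|\cR|\le Ce^{-4\si\tau},\qquad|D\cR|\le Ce^{-3\si\tau}.
\]

\emph{The density.} By (\ref{eqy}), $|\nu(\tau)-\nu(\tau_0)|\le C$, and
\[
\pt\log\big(n^{1-K}\langle y\rangle\big)\le-(1-K)H+\max_i(P_i-KH)_++C|\cR|\le-4\si+Ce^{-4\si\tau}.
\]
Now (\ref{compare}) and (\ref{data}) give $\mu\le Ce^{-4\si\tau}$. By (\ref{interp}), the first and second $D$-derivatives of $(f,\omega,a,\mu)$ are all at most $Ce^{-3\si\tau}$.

\emph{The second fundamental form.} It follows that $|\cG|\le Ce^{-4\si\tau}$ and $|D\cG|\le Ce^{-3\si\tau}$. From $\pt P=\cG$ and $(\pt+\theta)DP=D\cG$ we get
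\begin{equation}\label{Pclose}
|P(\tau)-P(\tau_0)|\le Ce^{-4\si\tau_0},\qquad|DP|\le Ce^{-3\si\tau}.
\end{equation}

\emph{The velocity.} We claim that, at each fixed $x$,
\begin{equation}\label{monotone}
\langle y(\tau')\rangle\le C\langle y(\tau)\rangle\qquad\text{for }\tau_0\le\tau'\le\tau<\tau_1.
\end{equation}
On an interval where $|y|\ge1$, put $\bar y=y/|y|$ and $q=\bar y\cdot(P-KH)\bar y$. By (\ref{eqy}) and the bound on $\pt P$,
\[
\pt\log|y|=q+O(e^{-4\si\tau}),\qquad\pt q=2|(P-KH-q)\bar y|^2+O(e^{-4\si\tau}).
\]
Hence $q-Ce^{-4\si\tau}$ is non-decreasing for a suitable $C$, and $\log|y|$ differs from a convex function by at most $C$. Suppose that $|y(\tau')|>1$, and take the largest such interval in $[\tau_0,\tau]$ containing $\tau'$. At its endpoints $|y|$ equals $1$, $|y(\tau_0)|$ or $|y(\tau)|$. Since $|y(\tau_0)|\le C$, this proves (\ref{monotone}).

Differentiating the equation for $y$ gives
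\[
\pt Dy=(P-KH-\theta)Dy+O\big(e^{-3\si\tau}\langle y\rangle\big),
\]
where $P-KH-\theta\le-4\si$. By (\ref{monotone}),
\[
|Dy(\tau)|\le Ce^{-4\si\tau}+C\int_{\tau_0}^\tau e^{-4\si(\tau-\tau')}e^{-3\si\tau'}\langle y(\tau')\rangle\,d\tau'\le Ce^{-3\si\tau}\langle y(\tau)\rangle.
\]
So $|Dv|+|D\xi|\le Ce^{-3\si\tau}$, by (\ref{compare}). The equation $(\pt+\theta)D(\psi+\xi)=DH+D\cR$ gives the same bound for $D\psi$. This establishes (\ref{decay}) on $[\tau_0,\tau_1)$. A last use of (\ref{interp}) gives $|D^2P|+|D^2U|\le Ce^{-2\si\tau}$.

\emph{Continuation.} The left side of (\ref{boot}) is thus at most $Ce^{-2\si\tau}$. Together with (\ref{Pclose}), this improves every condition in (\ref{boot2}) if $\tau_*$ is large.

Suppose that $\tau_1<\infty$. Proposition \ref{energy} holds at every order, so all spatial derivatives of $Z$ are bounded on $[\tau_0,\tau_1)$. By lemma \ref{ode}, (\ref{frame}) and (\ref{eqf}), so are $\xi$, $\psi$, $f^{-1}$, and $\log n$ with its spatial derivatives. The equations then bound all time derivatives. The solution therefore extends smoothly to $\tau_1$, where it induces an initial data set with $\phi=\tau_1$ and $e_0\phi>0$. By local existence and uniqueness it continues beyond $\tau_1$ in the same gauge, with (\ref{boot2}) still valid. This contradicts the maximality of $\tau_1$.
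\end{proof}

\subsection{Solution to the original problem.}

\begin{proof}[Proof of theorem \ref{main}]
Let $P_*=H_*\operatorname{diag}(p_1,p_2,p_3)$. By (\ref{range}) we can choose $\theta$ with
\[
H_*(p_3-K)_+<\theta<H_*(1-p_3).
\]
Then $\mathfrak m(P_*)>0$. Put $\si=\mathfrak m(P_*)/6$ and $\Lambda=|P_*|+1$, and let $N$ be given by proposition \ref{global}.

For the solution (\ref{bianchi}), with the frame $l_i^{-1}\partial_i$, the quantities $\omega,a,v,\xi,\partial\psi$ vanish. Also $P\to P_*$, and $f$ and $\mu$ are $O(e^{-6\si\tau})$. So there is an $M$ such that the hypotheses of proposition \ref{global} hold strictly for all large $\tau_0$. Fix such a $\tau_0\ge\tau_*$. By Cauchy stability and the implicit function theorem, the developments of nearby data contain a space-like Cauchy surface $\{\phi=\tau_0\}$ on which those hypotheses still hold. Here we transport $x$ from the initial slice along the gradient of $\phi$, and obtain the frame by the Gram-Schmidt process. We thus have a solution on $[\tau_0,\infty)\times\TT$ which satisfies (\ref{decay}).

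Since $\cG=O(e^{-4\si\tau})$, (\ref{eqP}) shows that $P$ converges uniformly, at this rate, to a continuous $P_\infty$ with $H_\infty^2-|P_\infty|^2=1$. By (\ref{Pclose}), $P_\infty$ is as close to $P_*$ as we wish, if we first take $\tau_0$ large and then the data close. The principal curvatures are $P_i/n$, and $\pt\log n=-H$. This proves (b). Part (d) follows from (\ref{decay}), because $E_iU=f_i^AD_AU$.

The trace of (\ref{einstein}) gives $n^2R=-1+(1-3K)r^2\mu$, which tends to $-1$. The slices are compact, so $\tau\to\infty$ along every causal curve that is past inextendible in $[\tau_0,\infty)\times\TT$. Its length is at most $\int_{\tau_0}^\infty\sup_xn\,d\tau<\infty$, and $R\to-\infty$ along it. Consequently, no time-like curve can leave this region to the past in a $C^2$ extension. In particular, the region is the whole past of $\{\phi=\tau_0\}$ in the maximal development. This proves (a) and (c).
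\end{proof}

\begin{proof}[Proof of theorem \ref{spikes}]
By uniqueness, the solution is invariant under $x\mapsto-x$. Hence $v=0$ at $x=0$. The line $x=0$ is then a flow line, and so $\Omega(\tau_0,0)\ne0$.

The vector field $v_iE_i$ has coordinate gradient $D(v_if_i)=O(e^{-3\si\tau})$. Its flow maps are therefore uniformly Lipschitz, and they fix the origin. Take a disc of small radius $\rho$ centered at $0$, in a plane on which $\Omega(\tau_0,0)$ does not vanish. The flux of $\Omega$ through it is at least $\rho^2/C$ in absolute value, and by (\ref{kelvin}) it is preserved by the flow. The boundary of the transported disc has length at most $C\rho$. By Stokes' theorem, for each $\tau$ there is a point $x_\tau$ with
\[
|x_\tau|\le C\rho,\qquad|w(\tau,x_\tau)|\ge\rho/C,
\]
where $w$ is measured in the coordinate basis.

From the definitions and (\ref{frame}),
\[
y_j=e^{-K\nu}w(n^{K-1}E_j),\qquad\pt(n^{K-1}E_i)=(P-KH)_{ij}\,n^{K-1}E_j.
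\]
Since $K<p_1$ and $\epsilon$ is small, $P-KH\ge4l$ for some $l>0$ and all large $\tau$. As $\nu$ is bounded, it follows that $|y|\ge e^{4l\tau}|w|/C$. We choose $\rho=e^{-2l\tau}$ and obtain
\[
\Gamma(\tau,x_\tau)\ge|y(\tau,x_\tau)|\ge e^{2l\tau}/C.
\]
Next, $\psi=\nu-\xi-\log n=H_\infty\tau-\xi+O(1)$, and $H_\infty$ is continuous. Hence $\psi(\tau,0)-\psi(\tau,x_\tau)\ge l\tau$ for large $\tau$. Because $|x_\tau|\le Ce^{-2l\tau}$, both inequalities follow, the second by the mean value theorem.

It remains to construct data. On a slice of (\ref{bianchi}), keep the metric, $\phi$ and $\varrho$ unchanged. Add $h\cos x^1$, with $h\ne0$ small, to the frame components $k_{12}=k_{21}$ of the second fundamental form $k_{ij}=g(\nabla_{e_i}e_0,e_j)$. The momentum constraint becomes
\[
v_1=v_3=0,\qquad(1+K)\varrho\,\frac{v_2}{1-v_2^2}=\frac{h}{l_1}\sin x^1,
\]
which determines $v$. The Hamiltonian constraint then determines $e_0\phi>0$ algebraically. These data are invariant under $x\mapsto-x$, have non-zero vorticity at $0$, and tend smoothly to the homogeneous data as $h\to0$.
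\end{proof}

\section{Further remarks.}\label{further}

The lower bound in (\ref{range}) is the subcriticality condition of \cite{FRS}, which is already imposed when there is no fluid. The upper bound has the following formal explanation. Drop $\cR$ from (\ref{eqy}) and freeze $P=P_*$. Then $y_3$ is $e^{H_*(p_3-K)\tau}$ times a function of $x$, while $E_3$ has size $e^{-H_*(1-p_3)\tau}$. At a generic zero of $y$, the derivative $E_3v_3$ is therefore of size
\[
e^{H_*(2p_3-1-K)\tau}.
\]
Thus the discarded terms decay exactly when $p_3<\frac{1+K}{2}$. This suggests that (\ref{range}) is the optimal range for part (d) of theorem \ref{main}. We have not proven this, and we make no claim about the solutions outside that range.

Proposition \ref{global} allows the fluid variables and the rescaled geometry to be far from homogeneous, provided that $\tau_0$ is large. In this respect it is a counterpart for fluids of the result of \cite{OPR}. It does require a single $\theta$ to work at all points of $\TT$.

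Finally, we have only shown that the limiting Kasner exponents are continuous. The spikes act as a source in the equation for $P$, and we do not determine how much further regularity survives.

\appendix

\section{Calculus inequalities.}

Let $\|D^kz\|$ be the sum of the $L^2$ norms of the derivatives of order $k$. For $|I|+|I'|=k$,
\begin{equation}\label{moser1}
\|D^Iz\,D^{I'}z'\|\le C\big(\|z\|_\infty\|D^kz'\|+\|z'\|_\infty\|D^kz\|\big).
\end{equation}
Let $F$ be smooth near a fixed compact set containing the range of $z$. For $1\le|I|\le k$,
\begin{gather}
\|[D^I,F(z)]Dz'\|\le C\big(\|Dz\|_\infty|z'|_k+\|Dz'\|_\infty|z|_k\big),\label{moser2}\\
\|D^IF(z)-F'(z)D^Iz\|\le C\|Dz\|_\infty|z|_k.\label{moser3}
\end{gather}
For $j=1,2$ and $N\ge5$,
\begin{equation}\label{GN}
\|D^jz\|_\infty\le C\|z\|_\infty^{1-t}\big(e^{3\theta\tau/2}\|D^{N-1}z\|\big)^t,\qquad t=\frac{j}{N-5/2}.
\end{equation}
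For $D=\partial$ these are the Moser and Gagliardo-Nirenberg inequalities \cite[Chapter 13, Section 3]{T}. The homogeneous forms hold on $\TT$, as one sees by subtracting the mean. Inequality (\ref{moser3}) is (\ref{moser2}) applied to $F'$, with $z'=z$ and one derivative fewer. At each fixed order the inequalities are homogeneous in the number of derivatives. Multiplying by the appropriate power of $e^{-\theta\tau}$ gives the stated versions, with constants independent of $\tau$ and $\theta$.

\section{Derivation of the reduced system.}\label{derivation}

Here we prove lemma \ref{gravity}. Since $\grad\phi=-n^{-1}e_0$ and $n\dive e_0=-H$, the equation $\Box_g\phi=0$ is equivalent to $\pt\log n=-H$. The commutators in (\ref{frame}) follow from (\ref{conn}) and the absence of torsion, with
\[
c_{ijk}=a_i\delta_{jk}-a_j\delta_{ik}+\ve_{jkl}\omega_{il}-\ve_{ikl}\omega_{jl}.
\]
Koszul's formula recovers $\omega$ from $(c,a)$. Differentiating $[E_i,E_j]=c_{ijk}E_k$ and $a_i=E_i\log n$ in $\tau$ gives (\ref{eqc}) and (\ref{eqa}).

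Let $G_{\alpha\gamma\lambda}=g(\nabla_{E_\alpha}e_\gamma,e_\lambda)$ and $R_{\alpha\beta\gamma\lambda}=g(R(E_\alpha,E_\beta)e_\gamma,e_\lambda)$, where $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$. Then $R_{\alpha\beta\gamma\lambda}\simeq E_\alpha G_{\beta\gamma\lambda}-E_\beta G_{\alpha\gamma\lambda}$, that is,
\begin{align*}
R_{0i0j}&\simeq-\pt P_{ij}-E_ia_j,&\tfrac14\ve_{ikl}\ve_{jpq}R_{klpq}&\simeq\ve_{ikl}E_k\omega_{lj},\\
\tfrac12\ve_{jkl}R_{0ikl}&\simeq\pt\omega_{ij},&\tfrac12\ve_{ikl}R_{kl0j}&\simeq-\ve_{ikl}E_kP_{lj}.
\end{align*}
By (\ref{einstein}), $n^2\Ric(e_\alpha,e_\beta)$ is $\delta_\alpha^0\delta_\beta^0$ plus $\mu$ times a polynomial in $v$. Hence $R_{\alpha\beta\gamma\lambda}\simeq W_{\alpha\beta\gamma\lambda}$, where $W$ denotes $n^2$ times the frame components of the Weyl tensor. Because $W$ is trace-free,
\[
W_{0i0j}=-\tfrac14\ve_{ikl}\ve_{jpq}W_{klpq},\qquad\ve_{jkl}W_{0ikl}=\ve_{ikl}W_{kl0j},\qquad W_{ij0i}=0.
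\]
The first two identities are the first two equations of (\ref{sym}). The third gives $E_jH\simeq E_iP_{ij}$, which turns (\ref{eqa}) into the last one. The system is symmetric, since the scalar product of its spatial part with $(P,\omega,a)$ is
\[
E_i(P_{ij}a_j)+E_k(\ve_{ikl}\omega_{ij}P_{lj}).
\]

Finally, let $k=-P/n$, and let bars refer to $g_\tau$. In a Fermi propagated frame, the evolution equation for $k$ and the Gauss equation are
\begin{gather*}
e_0k_{ij}+(\tr k)k_{ij}=-\overline{\Ric}_{ij}+n^{-1}\overline\nabla_i\overline\nabla_jn+\Ric(e_i,e_j),\\
\overline R+(\tr k)^2-|k|^2=2\Ric(e_0,e_0)+R.
\end{gather*}
As $\pt\log n=-H$, the left side of the first equation is $-n^{-2}\pt P_{ij}$. The quantities $n^2\overline{\Ric}_{ij}$ and $n\overline\nabla_i\overline\nabla_jn$ involve only $\omega$, $a$ and their derivatives $E_i$, and are of the form $\cG$. So is $n^2\Ric(e_i,e_j)$, because $e_i\phi=0$. Since $n^2(2\Ric(e_0,e_0)+R)=1+\cG$, we obtain (\ref{eqP}).

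\end{document}
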